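# Internal waves in generic planar aquaria: sharp long-time asymptotics

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dyatlov, Wang and Zworski described the long-time behaviour of forced internal waves in smooth λ-simple planar domains with Morse–Smale ray dynamics. We remove λ-simplicity, allowing non-convex boundaries, holes and corners. The resulting hypothesis is open and dense among all smooth bounded planar domains. We also allow $L^2$ forcing, and obtain the optimal rate of convergence, the endpoint regularity of the limiting profile and the exact growth rate of the energy.

## 1. Introduction

Let $\Omega\subset\mathbb R^2$ be bounded and open, let $0<\lambda<1$, and let $f$ be real. Consider
$$(\partial_t^2\Delta+\partial_{x_2}^2)u=f\cos\lambda t,\qquad u|_{t=0}=\partial_tu|_{t=0}=0,\qquad u|_{\partial\Omega}=0 .$$
Give $\mathcal H=H^1_0(\Omega)$ the inner product $\langle u,v\rangle=\int\nabla u\cdot\nabla\bar v\,dx$, with norm $\|\cdot\|$. The operator $P=\Delta^{-1}\partial_{x_2}^2$ is self-adjoint on $\mathcal H$, and $0\le P\le1$. With $g=\Delta^{-1}f$, the solution is
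$$u(t)=\frac{\cos\lambda t-\cos t\sqrt P}{P-\lambda^2}\,g. \tag{1}$$
We use the coordinates
$$a=\frac{x_1}\lambda+\frac{x_2}{\sqrt{1-\lambda^2}},\qquad b=-\frac{x_1}\lambda+\frac{x_2}{\sqrt{1-\lambda^2}},$$
in which $\partial_{x_2}^2-\lambda^2\Delta=4\partial_a\partial_b$. All geometric terms refer to the $(a,b)$-plane.

### 1.1 Previous results

A smooth domain is *λ-simple* if $a$ and $b$ each have exactly two critical points on $\partial\Omega$, both nondegenerate. Such domains are simply connected, and they are not dense even among simply connected domains.

Suppose that $\Omega$ is λ-simple, that its chess billiard is Morse–Smale, and that $f\in C_c^\infty(\Omega)$. Dyatlov, Wang and Zworski [DWZ, Theorem 1] proved that
$$u(t)=\operatorname{Re}(e^{i\lambda t}u^+)+r(t)+e(t). \tag{2}$$
Here $u^+\in H^{1/2-}$ is conormal to the closed rays, $r(t)$ is bounded in $H^1$, and $e(t)\to0$ in $H^{1/2-}$, with no stated rate.

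Li [Li] extended (2) to λ-simple domains with straight corners, each of which is an extremum of exactly one of $a,b$. Corners that trap rays, and hence all triangles, are explicitly left out there. For certain triangles, Troitskaya [Tr] proved absolute continuity of $P$ on an explicitly constructed subspace. Still under λ-simplicity, Colin de Verdière and Li [CL] treated Diophantine dynamics, and Jézéquel and Wang [JW] treated the stationary problem with small viscosity. Models without boundary, including their energy growth, were studied by Colin de Verdière and Saint-Raymond [CS].

### 1.2 The hypothesis

A *domain* is a bounded connected open set bounded by finitely many disjoint piecewise $C^\infty$ Jordan curves, with interior angles in $(0,2\pi)$. A smooth boundary point is *characteristic* if its tangent is vertical or horizontal. Let $Z$ consist of the corners and the characteristic points. The other boundary points are *regular*. A corner is *trapping* if its closed tangent sector, minus the vertex, lies in an open quadrant.

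A *chord* $c$ is a maximal open vertical or horizontal segment in $\Omega$. Its length is $|c|$. If an oriented chord $c$ ends at a regular point, let $Tc$ be the other chord at that point, oriented away from it. The map $T$ is injective, and its orbits are called *rays*. A *separatrix* is a ray starting at a point of $Z$. A *connection* is a separatrix that also ends in $Z$. A separatrix that starts tangentially at a concave characteristic point is *grazing*.

The *transverse coordinate* of an oriented chord is
$$y=\pm a\ \text{ if its direction is }\pm\partial_b,\qquad y=\pm b\ \text{ if its direction is }\pm\partial_a .$$
Parametrize $\partial\Omega$ by $(a(\theta),b(\theta))$, with $\Omega$ on the left. At a regular point the inward chord directions are $\operatorname{sgn}(a')\partial_b$ and $-\operatorname{sgn}(b')\partial_a$. The incoming and outgoing coordinates therefore satisfy
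$$(y_{\rm in}',y_{\rm out}')=(-|a'|,-|b'|)\quad\text{or}\quad(|b'|,|a'|), \tag{3}$$
according as the incoming chord is vertical or horizontal. So each reflection is an increasing local diffeomorphism in $y$.

Let $J_n(c)>0$ be the product of the derivatives of the first $n$ reflections. A closed ray of period $n$ is *attracting* if $J_n<1$ and *repelling* if $J_n>1$. In either case it is *hyperbolic*. Reversal exchanges the two cases.

**Definition.** The pair $(\Omega,\lambda)$ satisfies **(MS)** if:

* **(M1)** The curvature is nonzero at characteristic points, and no one-sided tangent at a corner is vertical or horizontal. In particular $Z$ is finite.
* **(M2)** There are no connections.
* **(M3)** Every infinite forward orbit is a hyperbolic closed ray, converges to one, or converges to a trapping corner.

The hypotheses of [DWZ] and of [Li] imply (MS). Indeed, in those settings every orbit of the chess billiard converges to a hyperbolic periodic orbit, and a connection would make a point of $Z$ periodic, which is excluded there.

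### 1.3 New results

Functions on $\Omega$ are extended by zero.

**Theorem 1.** *Assume (MS). Then $P$ has purely absolutely continuous spectrum near $\lambda^2$. For every real $f\in L^2(\Omega)$ the limit*
$$u^+=\lim_{\varepsilon\to0+}(P-(\lambda-i\varepsilon)^2)^{-1}g$$
*exists in $L^2$, and (2) holds with*
$$\|u^+\|_{B^{1/2}_{2,\infty}(\mathbb R^2)}+\|r(t)\|\le C\|f\|_{L^2},\qquad \|e(t)\|_{H^s(\mathbb R^2)}\le C_s\,t^{s-1/2}\|f\|_{L^2}$$
*for $t\ge1$ and $0\le s<\frac12$. Moreover*
$$\|u(t)\|^2=\kappa t+o(t),\qquad \kappa=\frac1{2\lambda}\operatorname{Im}\int fu^+dx .$$
*If $f\in C_c^\infty(\Omega)$, the remainder $o(t)$ is $O(1)$.*

**Theorem 2.** *Assume (MS), and let $f\in C_c^\infty(\Omega)$ be real.*

*(i) $\operatorname{WF}(u^+)$ is contained in the union of the sets $\{(x,-\tau\,dy):x\in c,\ \tau>0\}$. Here $c$ runs over the oriented chords of attracting closed rays, of grazing separatrices, and of separatrices starting at corners.*

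*(ii) If $c$ lies on a grazing separatrix, there is a smooth $h$ such that $u^+-h(y)(y-y(c)-i0)^{1/2}$ has no wave front set conormal to $c$.*

*(iii) Let $\Omega$ be simply connected, and let $\gamma$ be a closed ray with winding number function $\operatorname{ind}_\gamma$. If $\int f\operatorname{ind}_\gamma dx\ne0$, then $u^+\notin H^{1/2}_{\rm loc}(\Omega)$ and $\kappa>0$. Furthermore, no decomposition (2) with $r$ bounded in $H^1(\Omega)$ has $\|e(t)\|_{H^s(\Omega)}=O(t^{s-1/2-\delta})$ for some $0\le s<\frac12$ and $\delta>0$.*

**Theorem 3.** *(i) For each $\lambda$, (MS) holds on an open dense subset of the space of all smooth domains, with the $C^\infty$ topology on boundary embeddings.*

*(ii) Every triangle satisfies (MS) for all $\lambda$ except the at most three values for which a side is characteristic. In particular, for a triangle $P$ has no singular continuous spectrum.*

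Thus (2) holds in a generic smooth domain of any topology. The rate, the endpoint regularity, the energy law and the class of data go beyond the theorems of [DWZ] and [Li] even in their settings. Theorem 2(iii) shows that the exponents are optimal. In those settings our $u^+$ is the same distribution as theirs, so their finer conormal descriptions still apply. Like them, we require closed rays to be hyperbolic.

**Method and credit.** We prove a strict Mourre estimate using a vector field tangent to $\partial\Omega$. Mourre theory was applied to models without boundary in [CS], and a related boundary-preserving complex deformation of λ-simple domains appears in [JW]. We construct the field by a duality argument in the spirit of Sullivan [Su]. Theorem 3(i) adapts Peixoto's method [Pe]. The obstruction in Theorem 2(iii) goes back to John [Jo]. Singularities on grazing rays are familiar in the physics literature [RGV].

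## 2. Escape fields give the asymptotics

An *escape field* on a bounded open set $\Omega$ is a smooth, bounded, complete real vector field $X=\alpha\partial_a+\beta\partial_b$ on $\Omega$ such that:

* **(E1)** $\partial_b\alpha\ge\delta_0$ and $\partial_a\beta\ge\delta_0$ for some $\delta_0>0$.
* **(E2)** $X^kS$ is bounded for every $k\ge0$, where $S$ is the trace-free part of the Jacobian matrix of $X$.

**Proposition 4.** *The conclusions of Theorem 1 hold for every bounded open set that has an escape field.*

*Proof.* **Step 1: the conjugate operator.** Let $\Phi_\tau$ be the flow of $X$, and put $U_\tau u=u\circ\Phi_\tau$. The matrix $M_\tau=(\det\Phi_\tau')^{-1/2}\Phi_\tau'$ has determinant one and solves $\partial_\tau M_\tau=(S\circ\Phi_\tau)M_\tau$. By (E2), $\tau\mapsto M_\tau^{\pm1}$ is smooth with values in $L^\infty$.

Since the dimension is two, for every constant matrix $K$ we have
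$$\int K\nabla U_\tau u\cdot\nabla U_\tau\bar v\,dx=\int KM_{-\tau}^{-\top}\nabla u\cdot M_{-\tau}^{-\top}\nabla\bar v\,dx .$$
As $C_c^\infty(\Omega)$ is dense and invariant, $U_\tau$ is a $C_0$-group on $\mathcal H$. The formula also shows that $\Gamma_\tau=U_\tau^*U_\tau$ and $U_\tau^*PU_\tau$ are smooth in operator norm. The generator $D$ acts as $X$ on its domain.

Let $\mathcal A$ be the algebra of bounded operators $L$ for which
$$U_{-\tau}LU_\tau=\Gamma_\tau^{-1}U_\tau^*LU_\tau$$
is smooth in norm. Its elements preserve $\operatorname{Dom}D$, and $[D,\mathcal A]\subset\mathcal A$. We have $P\in\mathcal A$. The self-adjoint operator $B=\frac12\Gamma_0'$ also lies in $\mathcal A$, because $U_\tau^*BU_\tau=\frac12\Gamma_\tau'$.

The operator $D-B$ is skew-symmetric and generates a $C_0$-group, which is therefore unitary. Hence
$$A=i(D-B)$$
is self-adjoint, and $[A,\mathcal A]\subset\mathcal A$.

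Duhamel's formula gives $\|\operatorname{ad}_A^ke^{itP}\|\le C_k\langle t\rangle^k$. By Fourier inversion, all iterated commutators of $A$ with smooth functions of $P$ are bounded. We write $\|u\|_k=\|\langle A\rangle^ku\|$.

Any $u\in\mathcal H$ can be written as $(A+i)v$. Since $X$ is bounded, $\|u\|_{L^2}\le\|Xv\|_{L^2}+C\|v\|\le C\|v\|$. This and duality give
$$\|u\|_{L^2}\le C\|u\|_{-1},\qquad \|g\|_1\le C\|f\|_{L^2}. \tag{4}$$

**Step 2: the Mourre estimate.** Put $Q=P-\lambda^2$, so that $\langle Qu,u\rangle=4\operatorname{Re}\int u_a\bar u_b\,dx$. For $u\in C_c^\infty(\Omega)$,
$$\frac d{d\tau}\Big|_{0}\langle QU_\tau u,U_\tau u\rangle=4\int\Big(\operatorname{div}\big(\operatorname{Re}(u_a\bar u_b)X\big)+\alpha_b|u_a|^2+\beta_a|u_b|^2\Big)dx\ge\delta_1\|u\|^2$$
with $\delta_1>0$. Since $D=B-iA$, this says that
$$-i[P,A]+BQ+QB\ge\delta_1 .$$

Let $H$ be a smooth strictly increasing function of $P$, where the function equals the square root near $\lambda^2$. Then $H-\lambda=Q/(2\lambda)+Qh(P)Q$ with $h$ smooth. For a short open interval $I\ni\lambda$, the projection $E=\mathbf 1_I(H)$ satisfies $\|QE\|=O(|I|)$. If $I$ is small enough, it follows that
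$$E\,i[-H,A]\,E\ge\delta_2E,\qquad\delta_2>0 .$$

We use two known consequences of this estimate and of the boundedness of the iterated commutators. Let $\psi\in C_c^\infty(I)$.

* *Mourre's theorem* ([Mo], [ABG, Ch. 7]). The operator $\langle A\rangle^{-1}(H-z)^{-1}\langle A\rangle^{-1}$ extends norm-continuously to $I$ from each half-plane. Thus the spectrum in $I$ is purely absolutely continuous, vectors in $\operatorname{Dom}A$ have continuous spectral densities on $I$, and
$$\int_{\mathbb R}\|e^{i\tau H}\psi(H)v\|_{-1}^2\,d\tau\le C\|v\|^2. \tag{5}$$
* *The minimal velocity estimate* ([HSS, Theorem 1.1], applied to $-H$). For $0<\nu<\delta_2/2$, all $m$ and $\tau\ge1$,
$$\|\mathbf 1(A<\nu\tau)\,e^{i\tau H}\psi(H)\,\mathbf 1(A>-\nu\tau)\|\le C_m\tau^{-m}. \tag{6}$$

**Step 3: the decomposition.** Take a real $\varphi\in C_c^\infty(I)$ equal to $1$ near $\lambda$, and set $\psi(x)=\varphi(x)/(x+\lambda)$. Define
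$$u_0=\frac{1-\varphi(H)}{P-\lambda^2}g\in\mathcal H,\qquad w(t)=-i\int_0^te^{i\tau(H-\lambda)}\psi(H)g\,d\tau .$$
By (1),
$$u(t)=\operatorname{Re}\big(e^{i\lambda t}(w(t)+u_0)\big)-\cos(t\sqrt P)u_0 .$$

Let $L_t=\int_t^{2t}e^{i\tau(H-\lambda)}\psi(H)\,d\tau$ for $t\ge1$. Estimate (5) and its dual give
$$\|L_tv\|_{-1}\le Ct^{1/2}\|v\|,\qquad\|L_tv\|\le Ct^{1/2}\|v\|_1 .$$
Split $g=g'+g''$, where $g'=\mathbf 1(A>-\nu t)g$. Then $\|g''\|\le Ct^{-1}\|g\|_1$, so $\|L_tg''\|_{-1}\le Ct^{-1/2}\|g\|_1$. By (6),
$$\|L_tg'\|_{-1}\le\|\mathbf 1(A<\nu t)L_tg'\|+(\nu t)^{-1}\|L_tg'\|\le Ct^{-1/2}\|g\|_1 .$$
Consequently
$$\|w(2t)-w(t)\|_{-1}\le Ct^{-1/2}\|f\|_{L^2},\qquad\|w(2t)-w(t)\|\le Ct^{1/2}\|f\|_{L^2}. \tag{7}$$

By (4) and interpolation, $\|w(2t)-w(t)\|_{H^s}\le Ct^{s-1/2}\|f\|_{L^2}$ for $0\le s\le1$. Summing dyadically, we find that $w(\infty)$ exists in $H^s$ for $s<\frac12$. Set
$$u^+=w(\infty)+u_0,\qquad r(t)=-\cos(t\sqrt P)u_0,\qquad e(t)=\operatorname{Re}\big(e^{i\lambda t}(w(t)-w(\infty))\big).$$
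This gives (2), with the stated bounds on $r$ and $e$.

For every $t\geq 1$, $u^+$ is the sum of a term of size $O(t^{1/2})$ in $H^1$ and a term of size $O(t^{-1/2})$ in $L^2$. So $u^+\in(L^2,H^1)_{1/2,\infty}=B^{1/2}_{2,\infty}$, with the stated bound.

The Abel means of $w$ are $(H-\lambda+i\varepsilon)^{-1}\psi(H)g$. They differ from $(P-(\lambda-i\varepsilon)^2)^{-1}\varphi(H)g$ by a uniformly bounded operator applied to $\varepsilon(H-\lambda+i\varepsilon)^{-1}g$. This vector tends to $0$ because $\lambda$ is not an eigenvalue of $H$. Hence $u^+$ is the limit in Theorem 1.

**Step 4: smooth data.** For $f\in C_c^\infty(\Omega)$ we have $D^*\Delta^{-1}f=-\Delta^{-1}\operatorname{div}(fX)$. Since $D^*=B+iA$, induction gives $g\in\operatorname{Dom}A^k$ for all $k$. The same then holds for $u_0$ and $\psi(H)g$. By (6),
$$\|\mathbf 1(A<\nu\tau)e^{i\tau H}\psi(H)g\|=O(\tau^{-\infty}). \tag{8}$$
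We also have $\|e^{i\tau H}\psi(H)g\|_{2N}=O(\tau^{2N})$. By Cauchy–Schwarz, (8) therefore holds in every norm $\|\cdot\|_N$.

**Step 5: energy.** Let $k$ be the spectral density of $H-\lambda$ for the vector $\psi(H)g$. It is continuous and compactly supported. By (1),
$$\|u(t)\|^2=\int K_t(x)k(x)\,dx+O(1),\qquad K_t(x)=\frac{\big(\cos\lambda t\,(1-\cos xt)+\sin\lambda t\,\sin xt\big)^2}{x^2}.$$
We have $0\le K_t\le4x^{-2}$ and $\int K_t=\pi t$. Hence $\|u(t)\|^2=\pi k(0)t+o(t)$.

The spectral density for $g$ at $0$ is $4\lambda^2k(0)$. Therefore
$$\operatorname{Im}\int fu^+dx=-\lim_{\varepsilon\to0+}\operatorname{Im}\langle(P-(\lambda-i\varepsilon)^2)^{-1}g,g\rangle=2\pi\lambda k(0).$$

If $f\in C_c^\infty$, then (8) shows that $\hat k$ decays rapidly, so $k$ is smooth. Write
$$k(x)=k(0)+k'(0)x\mathbf 1_{|x|\le1}+O(\min(x^2,1)).$$
Since $\int_{-1}^1xK_t\,dx=O(1)$, the remainder is $O(1)$. ∎

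**Lemma 5.** *If $X$ is an escape field and $f\in C_c^\infty(\Omega)$, then $\xi(X(x))\le0$ for all $(x,\xi)\in\operatorname{WF}(u^+)$.*

*Proof.* Let $W(\tau)=\langle\tau\rangle^N$ for $\tau\le0$, and $W(\tau)=\langle\tau\rangle^{-1}$ for $\tau>0$. By (7) and Step 4,
$$\sup_{t\ge0}\|W(A)(w(t)+u_0)\|<\infty .$$

Near a point where $X\ne0$, take coordinates $z$ with $X=\partial_{z_1}$. Let $\phi=\chi(z)e^{iz\cdot\eta}$, where $\chi$ is a cutoff and $\eta_1\ge\delta|\eta|\ge1$. Then $(iD+\eta_1)^j\phi=i^j(\partial_{z_1}^j\chi)e^{iz\cdot\eta}$. Commuting factors, we get
$$(A+\eta_1)^N=\sum_{j\le N}B_j(iD+\eta_1)^j,$$
with $B_j\in\mathcal A$ independent of $\eta$. So $\|\langle A+\eta_1\rangle^N\phi\|\le C|\eta|$.

Since $W(\tau)^{-1}\le C\eta_1^{1-N}\langle\tau+\eta_1\rangle^N$, we obtain
$$\Big|\int u^+\Delta\bar\phi\,dx\Big|=\lim_{t\to\infty}|\langle w(t)+u_0,\phi\rangle|\le C_N|\eta|^{2-N}.$$
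Thus $\operatorname{WF}(u^+)=\operatorname{WF}(\Delta u^+)$ contains no covector with $\eta_1>0$. ∎

## 3. Construction of an escape field

Assume (MS). Write $\mathcal DX=(\partial_b\alpha,\partial_a\beta)$.

**Lemma 6.** *Near each $p\in Z$ there is a field tangent to $\partial\Omega$ that satisfies (E1) and (E2). It is smooth up to the boundary, except that at a corner it is $O(\rho|\log\rho|)$, where $\rho$ is the distance to $p$.*

*Proof.* Put $p=0$. The conditions are symmetric in $a$ and $b$.

At a characteristic point, write the boundary as $a=h(b)$ with $h'(0)=0\ne h''(0)$. The field $X=(h''(0)+a)(h'(b)\partial_a+\partial_b)$ is tangent, and $\mathcal DX(0)=(h''(0)^2,1)$.

At a corner, we first work on the tangent sector. If the corner is trapping, take
$$X=\operatorname{sgn}(ab)\log|ab|\,(a\partial_a+b\partial_b),\qquad \mathcal DX=(|a/b|,|b/a|).$$

Otherwise we may assume that the sector contains half of the $a$-axis. That axis cuts the sector into pieces, and on each piece $a/b$ ranges over a line or a half-line. On each piece put $\beta_1=b\,h(a/b)$. Here $h'>0$, $h(z)=z$ for large $|z|$, and $h$ vanishes at the finite endpoint if there is one.

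Then $\beta_1=a$ near the $a$-axis. So $\beta_1$ is smooth away from $0$, is homogeneous of degree one, vanishes on both sides, and has $\partial_a\beta_1>0$. Let $\beta_0$ be smooth away from $0$, homogeneous of degree one, and equal to $b^2/a$ on the sides. For large $M$, the field
$$X=b\,\partial_a+(\beta_0+M\beta_1)\partial_b$$
is tangent and satisfies (E1).

In polar coordinates, both model fields have the form $(k_0\log\rho+k_1(\vartheta))\rho\partial_\rho+k_2(\vartheta)\partial_\vartheta$ with $k_0$ constant. Near $p$, the domain is $\vartheta_1(\rho)<\vartheta<\vartheta_2(\rho)$, with $\vartheta_j$ smooth up to $\rho=0$. Transport the model field by the map that preserves $\rho$, is affine in $\vartheta$, and takes the sector to this region.

Let $\mathcal R$ be the space of finite sums $\sum_j\rho(\log\rho)^jh_j(\rho,\vartheta)$, with $h_j$ smooth up to $\rho=0$. The transport changes the coefficients of $\rho\partial_\rho$ and $\partial_\vartheta$ by elements of $\mathcal R$. The Jacobian therefore equals $k_0\log\rho\cdot\mathrm{Id}+K(\vartheta)$ modulo $\mathcal R$, with the same $K$ as in the model. This gives (E1) near $p$. It also gives (E2), because $X$ preserves the space $C^\infty_\vartheta+\mathcal R$, which consists of bounded functions. ∎

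Put $q_n(c)=|T^nc|/J_n(c)$. Call an oriented chord *focusing* if its forward orbit is infinite and
$$q_n(c)\to\infty,\qquad\text{or}\qquad \inf_nq_n(c)>0\ \text{ and }\ |T^nc|\to0. \tag{9}$$

The first alternative holds on attracting closed rays and on rays converging to them. The second holds on rays converging to a trapping corner. To see this, place the corner at $0$. Two successive reflections then act by a smooth map $R$ with $R(0)=0$ and $0<R'(0)<1$. So $|T^{2n}c|$ and $J_{2n}(c)$ are both comparable to $R'(0)^n$, and likewise for odd indices.

By (M3), a chord that is not focusing either lies on a repelling closed ray or has a forward orbit ending in $Z$. Together with (M2), this shows that **every chord is focusing in at least one orientation**.

**Lemma 7.** *Let $\Omega'=\overline\Omega\setminus Z$. Let $\mathcal V$ be the space of smooth fields that are tangent to $\partial\Omega$ and compactly supported in $\Omega'$. Then $\mathcal D\mathcal V$ is dense in $C_0(\Omega';\mathbb R^2)$.*

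*Proof.* By Hahn–Banach, it suffices to show that finite signed measures $\mu_1,\mu_2$ on $\Omega'$ vanish if
$$\int\partial_b\alpha\,d\mu_1+\int\partial_a\beta\,d\mu_2=0\qquad\text{for all }\alpha\partial_a+\beta\partial_b\in\mathcal V. \tag{10}$$

*No mass on the boundary.* Let $d$ be a boundary defining function near a regular point, and let $\phi$ be a cutoff there. Take $\chi\in C_c^\infty(\mathbb R)$ with $\chi(0)=0$ and $\chi'(0)=1$. Testing with $\varepsilon\chi(d/\varepsilon)\phi\,\partial_a$ and letting $\varepsilon\to0$ gives $\int_{\partial\Omega}\phi\,(\partial_bd)\,d\mu_1=0$. Since $\partial_bd\ne0$, the measure $\mu_1$ vanishes on the boundary. The same holds for $\mu_2$.

*Invariance along chords.* In $\Omega$, (10) says that $\partial_b\mu_1=0$ and $\partial_a\mu_2=0$. The vertical lines through $Z$ cut $\Omega$ into finitely many chords and regions between two graphs. On each of these, $\mu_1=m_1(da)\otimes db$. Thus $\mu_1$ is the integral of length measure against a signed measure $m_1$ on the set of vertical chords. Similarly $\mu_2$ comes from a measure $m_2$ on horizontal chords.

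Let $m$ be the positive measure on oriented chords that equals $|m_1|$ or $|m_2|$ for each orientation. Then $\int|c|\,dm<\infty$.

*The reflection law.* Identify a short regular arc with the vertical chords ending on it, and also with the horizontal ones. Test (10) with a field supported near the arc whose boundary value is $\phi(\theta)(a',b')$. Integrating along chords gives
$$-\int\phi|a'|\,dm_1+\int\phi|b'|\,dm_2=0 .$$
Hence $|a'|\,|m_1|=|b'|\,|m_2|$ on the arc. By (3), $m(TE)=\int_EJ_1^{-1}dm$ for Borel sets $E$ in the domain of $T$.

*Conclusion.* Let $E$ be the set of focusing chords. Since $T$ is injective, every $\phi\ge0$ satisfies
$$\int_E\phi(T^nc)\,q_n(c)\,dm(c)\le\int\phi(c)\,|c|\,dm(c).$$
Take $\phi=1$. By Fatou's lemma, the first alternative in (9) holds only on a null set. Now take $\phi=\mathbf 1(|c|<\varepsilon)$, apply Fatou's lemma, and let $\varepsilon\to0$. This shows the same for the second alternative. So $m(E)=0$. Every chord has a focusing orientation, and therefore $m=0$. ∎

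**Proof of Theorem 1.** Cut off the fields of Lemma 6 and add them. This gives a tangent field $X_0$ such that both components of $\mathcal DX_0$ are at least $2\delta_0>0$ near $Z$. The componentwise positive part $h=(2\delta_0-\mathcal DX_0)_+$ belongs to $C_c(\Omega';\mathbb R^2)$. By Lemma 7, choose $Y\in\mathcal V$ with $\|\mathcal DY-h\|_\infty<\delta_0$.

Then $X=X_0+Y$ is bounded and satisfies (E1) and (E2). It is complete, because it is tangent to the boundary and is $O(\rho|\log\rho|)$ at corners. Proposition 4 applies. ∎

We record one more property of $X$. Along a ray, consider the quantity equal to $dy(X)/J_n(c)$ on the chord $T^nc$. It is continuous at reflections, because $X$ is tangent to the boundary. By (E1),
$$dy(X)/J_n(c)\ \text{ increases by at least }\ \delta_0\,q_n(c)\ \text{ along }T^nc. \tag{11}$$

## 4. Proof of Theorem 2

Let $\phi\in C^\infty(\overline\Omega)$ vanish on $\partial\Omega$ and near the corners. Passing to the limit in the resolvent equation gives $4\int u^+\phi_{ab}\,dx=\int f\phi\,dx$. Fix $v_0\in C^\infty(\mathbb R^2)$ with $4\partial_a\partial_bv_0=f$. Locally we then have
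$$u^+=v_0+F(a)+G(b),\qquad F,G\in L^2_{\rm loc}.$$
Near the boundary $f=0$, so there we may omit $v_0$.

For $\phi$ supported near a regular point, integration by parts gives $\int_{\partial\Omega}(F+G)\phi_b\,db=0$. Since $\phi_b$ is arbitrary on the boundary arc,
$$F(a)+G(b)=0\quad\text{a.e. on }\partial\Omega. \tag{12}$$

**Parts (i) and (ii).** Call an oriented chord $c$ *singular* if $(x,dy)\in\operatorname{WF}(u^+)$ for some $x\in c$. By the local form of $u^+$, this then holds for all $x\in c$, and singular chords account for the whole wave front set. By (12) and (3), $c$ is singular if and only if $Tc$ is.

If $c$ is focusing, then $\sum q_n(c)=\infty$. By (11), $dy(X)>0$ on $T^nc$ for large $n$. So Lemma 5 shows that $c$ is not singular.

A singular chord is therefore the reverse of a chord of an attracting closed ray or of a separatrix. It remains to examine separatrices starting at a characteristic point $p=0$. The symmetries $(a,b)\mapsto(b,a)$ and $(a,b)\mapsto(-a,-b)$ preserve the convention for $y$. So we may assume that the boundary is $a=\zeta(b)^2$, with $\zeta(0)=0$ and $\zeta'>0$. We regard $G$ as an $L^2$ function of $\zeta$ near $0$.

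*Convex case, $\Omega=\{a>\zeta^2\}$.* By (12), $G$ is even, so its wave front set at $0$ is symmetric. The separatrix is focusing, so one direction is absent. Hence both are absent.

*Concave case, $\Omega=\{a<\zeta^2\}$.* Here $u^+=F_\pm(a)+G(\zeta)$ on $\pm b>0$, with $F_\pm\in L^2$ near $0$. Moreover
$$F_+(a)=F_-(a)\quad(a<0),\qquad F_\pm(\zeta^2)=-G(\zeta)\quad(\pm\zeta>0). \tag{13}$$
The three separatrices point up, down and left, and all are focusing. Hence at $0$ the wave front sets of $F_-$ and $G$ contain only positive frequencies, and that of $F_+$ contains only negative ones.

So near $0$ each of these functions is the sum of a smooth function and a function in the Hardy space $H^2$ of a half-plane. The half-plane is the upper one for $F_-$ and $G$, and the lower one for $F_+$. Extend the smooth parts almost analytically, that is, so that their $\bar\partial$ vanishes to infinite order on $\mathbb R$. For complex $\zeta$ near $0$, define
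$$V(\zeta)=\begin{cases}-G(\zeta),&\operatorname{Im}\zeta>0,\\ F_\pm(\zeta^2),&\operatorname{Im}\zeta<0,\ \pm\operatorname{Re}\zeta>0.\end{cases}$$

By (13), the boundary values agree on the three separating half-lines. So, away from $0$, the distribution $\bar\partial V$ equals a function that is smooth on a full disc and flat on those half-lines. Thus $V$ is a smooth function plus a function holomorphic on a punctured disc.

The Hardy space bounds give $|V|\le C|\operatorname{Re}\zeta\,\operatorname{Im}\zeta|^{-1/2}$. So $V$ is integrable, and the singularity at $0$ is at most a simple pole. On the real axis $V=-G\in L^2$, so there is no pole. Hence $V$ is smooth. In particular $G$ is smooth, and the separatrix that is not grazing carries no singularity. This proves (i).

Since $\bar\partial V$ is flat at $0$, the Taylor series of $V$ is a power series in $\zeta$. We have
$$F_\pm(a)=V\big(\pm(a\mp i0)^{1/2}\big).$$
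Separate even and odd powers and apply Borel's lemma. This shows that $F_\pm$ equals a smooth multiple of $(\pm a-i0)^{1/2}$, modulo smooth functions. That form is preserved by increasing diffeomorphisms of $y$, so (12) propagates it along the separatrix. This proves (ii).

**Part (iii).** The form $\partial_a(u^+-v_0)\,da$ is closed, and hence exact. So $u^+=v_0+F+G$ globally, with $\partial_bF=\partial_aG=0$.

Let $R$ be the return map at a vertical chord of $\gamma$, with $y$ shifted so that $R(0)=0$. Apply the boundary condition at the successive reflections. This gives $F(R(y))-F(y)=h(y)$ a.e., where $h$ is smooth and
$$h(0)=-\oint_\gamma\partial_av_0\,da=\frac14\int f\operatorname{ind}_\gamma\,da\,db\ne0 .$$
Comparing both $F(y)$ and $F(R(y))$ with $F(y')$ for $y<y'<2y$, we obtain
$$\infty=\int_0^\delta|F(R(y))-F(y)|^2\frac{dy}y\le C\iint_{(0,C\delta)^2}\frac{|F(y)-F(y')|^2}{|y-y'|^2}\,dy\,dy' .$$
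So $F\notin H^{1/2}$ near $0$. Averaging in $b$ shows that $u^+\notin H^{1/2}_{\rm loc}(\Omega)$.

If $\kappa=0$, the smooth nonnegative density $k$ of Step 5 is $O(x^2)$. Then $w(t)$ is bounded in $\mathcal H$, and so $u^+\in\mathcal H$. This is a contradiction, so $\kappa>0$.

Finally, suppose that a decomposition with the faster rate exists. Put $t_j=2^{j+1}\pi/\lambda$ and
$$v_j=u(t_j)-r(t_j)=\operatorname{Re}u^++e(t_j).$$
Then $v_{j+1}-v_j$ is $O(2^{j/2})$ in $H^1$ and $O(2^{j(s-1/2-\delta)})$ in $H^s$. By interpolation these differences are summable in $H^{1/2}$, so $\operatorname{Re}u^+\in H^{1/2}$. Shifting $t_j$ by $\pi/(2\lambda)$ gives the same for $\operatorname{Im}u^+$. This is a contradiction. ∎

## 5. Proof of Theorem 3

In §§5.1–5.3 the domains are smooth and satisfy (M1). This is an open and dense condition, since it says that $a$ and $b$ are Morse functions on $\partial\Omega$. We call the reflection points of a ray its *vertices*.

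### 5.1 Three tools

**Continuation past $Z$.** Let a chord end at $p\in Z$. Rays just on its positive side, where $y$ is slightly larger, pass near $p$ and leave just on the positive side of a definite separatrix from $p$. We call that separatrix the *positive continuation* of the chord. The change of $y$ is continuous and increasing, and the offset tends to $0$ with the initial offset.

At a convex point the ray reflects twice and returns along the same chord. At the concave point of $\{a<b^2\}$ the three cases are:

* rightward continues upward, with $y\mapsto y^2$;
* upward continues leftward, with $y\mapsto\sqrt y$;
* downward continues downward, with $y\mapsto y$.

Thus positive continuation is a bijection from the chords ending at $p$ to those starting there. By reversal, the same statements hold on the negative side. A *cycle* is a cyclic sequence of connections in which each continues the previous one, always on the same side.

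**Twists.** Let $\chi\ge0$ be smooth on the boundary, and let $\phi_\varepsilon$ be the flow of $\chi\partial_\theta$. The *twist* replaces the boundary by $(a(\phi_\varepsilon(\theta)),b(\theta))$.

Let dots denote $\varepsilon$-derivatives and primes denote $\theta$-derivatives on the twisted boundary. At a moving vertex, $\dot a=a'(\dot\theta+\chi)$ and $\dot b=b'\dot\theta$. In both cases of (3) this gives
$$\frac{\dot y_{\rm out}}{|y_{\rm out}'|}=\frac{\dot y_{\rm in}}{|y_{\rm in}'|}+\chi. \tag{14}$$
So a positive twist pushes every oriented ray to its positive side. A twist *at* a regular point $x$ is one in which $\chi=1$ near $x$ and $\chi$ is supported in a short regular arc.

For the twist with $\chi\equiv1$, **all closed rays are hyperbolic for almost every small $\varepsilon$**. The argument is that of [DWZ, §2.2]. By (14), return maps satisfy $\partial_\varepsilon R_\varepsilon>0$. So the solutions of $R_\varepsilon(y)=y$ are covered by countably many smooth graphs $\varepsilon=\varepsilon(y)$. Non-hyperbolic closed rays correspond to their critical points, and Sard's theorem applies.

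**Limit sets.**

**Lemma 8.** *An infinite forward orbit that does not accumulate at $Z$ is closed or converges to a closed ray.*

*Proof.* Take four copies of $\overline\Omega\setminus Z$, one for each direction, and glue them along the boundary by the reflection rule. Using flow boxes as charts across the seams, we obtain a smooth surface with a nowhere vanishing vector field whose orbits are the rays. The surface has no compact component, since $Z\ne\emptyset$.

The given orbit has compact closure. Cut the field off outside a neighbourhood of this closure, and double a compact subsurface containing the support. Schwartz's theorem [Sc] says that a minimal set of a $C^2$ flow on a closed surface is a point, a periodic orbit, or a whole component. Hence the $\omega$-limit set contains a closed ray. Its return map is increasing, so an orbit accumulating on it coincides with it or converges to it. ∎

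Call a separatrix *captured* if it converges to a hyperbolic closed ray. This property is stable under perturbation of the domain.

**Criterion.** *If all separatrices are captured and all closed rays are hyperbolic, then (MS) holds.*

Indeed, there are then no connections. A forward orbit that passes close enough to $Z$ follows a separatrix and converges to the same closed ray. Lemma 8 handles all other infinite orbits.

### 5.2 Openness

Assume (MS). All separatrices are captured, and they remain so in nearby domains. The field $X$ of Section 3 is smooth on $\overline\Omega$. Transporting it by a diffeomorphism close to the identity gives a tangent field satisfying (E1) on any nearby domain. There, (11) rules out $J_n=1$ on a closed ray of period $n$. The criterion now gives (MS).

### 5.3 Density

Let $\mathcal U$ be a nonempty open set of domains. Shrink it so that (M1) holds and the separatrices are labelled continuously. We may also assume that $a$ and $b$ are each injective on $Z$, so that every separatrix has a regular vertex.

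Choose a domain in $\mathcal U$ with the largest number of captured separatrices, and shrink $\mathcal U$ around it. Then **the set of captured labels is constant on $\mathcal U$**. We show that it contains all labels. Every twist below is small enough to stay in $\mathcal U$.

**Step 1. In $\mathcal U$, a separatrix $\sigma$ that converges to a closed ray is captured.**

Suppose it converges from the positive side; the other case is symmetric. The return map satisfies $R(0)=0$ and $R(\delta)<\delta$ for some small $\delta>0$, and $\sigma$ meets $(0,\delta)$.

After a small positive twist with $\chi\equiv1$, the increasing map $R_\varepsilon$ sends $[0,\delta]$ into itself, and $\sigma$ still meets this interval. So $\sigma$ converges to a closed ray. For almost every $\varepsilon$ that ray is hyperbolic. By constancy, $\sigma$ is captured throughout $\mathcal U$.

**Step 2. No domain in $\mathcal U$ has a cycle.**

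Suppose there is one. On the relevant side of the cycle there is a continuous increasing return map $R$, with $R(y)\to0$ as $y\to0$.

If $R$ is the identity, twist at a vertex of one of the nearby closed rays, away from all connections. This preserves the cycle and makes $R$ different from the identity. Reversing the cycle if necessary, we then have $|R(y_0)|<|y_0|$ for some $y_0$. Suppose $y_0>0$; the other case is symmetric.

Make a small positive twist at a vertex of a connection $\sigma$ of the cycle. By (14), $R_\varepsilon$ sends $(0,y_0]$ into a compact subinterval of $(0,y_0)$. After the twisted vertex, $\sigma$ runs just on the positive side of the old cycle, so it meets $(0,y_0)$. Hence $\sigma$ converges to a closed ray, and Step 1 shows that it is captured. It was a connection before the twist, which contradicts constancy.

**Step 3. If some label is not captured, every domain in $\mathcal U$ has an infinite separatrix that is not captured.**

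Start with a separatrix that is not captured. If it is a connection, take successive positive continuations. By bijectivity and Step 2, we reach a connection $\sigma$ whose continuation $\sigma'$ is infinite.

If $\sigma'$ were captured, a small positive twist at a vertex of $\sigma$ would make $\sigma$ follow $\sigma'$ and be captured as well. This contradicts constancy, so $\sigma'$ is not captured.

**Step 4. All labels are captured.**

Suppose not. Choose a domain in $\mathcal U$ with the largest number of connections. Let $\sigma$ be an infinite separatrix that is not captured. By Step 1 and Lemma 8, $\sigma$ accumulates at $Z$. So it runs arbitrarily close to some chord ending in $Z$, in the same direction and on a fixed side.

Follow that chord backwards, passing from each connection to the one it continues on that side. By Step 2 this process stops at the reverse of an infinite separatrix $\sigma'$. Thus $\sigma$ has chords arbitrarily close to the reverse $c_*$ of the first chord of $\sigma'$.

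Let $x$ be the first vertex of $\sigma'$. It is not a vertex of any connection. Twist at $x$, with $|\varepsilon|\le\varepsilon_0$, so that all connections persist. By maximality, $\sigma$ remains infinite for all these $\varepsilon$. The transverse coordinate $y_n(\varepsilon)$ of its $n$th chord is therefore smooth on $[-\varepsilon_0,\varepsilon_0]$.

By (14) and induction, $\dot y_n\ge0$ for all $n$. Also by (14), $\dot y_n\ge\delta>0$ whenever the $n$th chord starts in a fixed small neighbourhood of $x$, with $\delta$ independent of $n$.

Choose $n$ so that, for $\varepsilon=0$, this chord starts sufficiently close to $x$ and has the direction of $c_*$. Then $y_n(\varepsilon)=y(c_*)$ for some $|\varepsilon|<\varepsilon_0$. For that $\varepsilon$, $\sigma$ ends in $Z$, which is a contradiction.

Thus all separatrices are captured throughout $\mathcal U$. A final twist with $\chi\equiv1$ makes all closed rays hyperbolic, and the criterion gives (MS). This proves Theorem 3(i).

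### 5.4 Triangles

Suppose no side is vertical or horizontal. The four extrema of $a$ and $b$ occur at three corners, so some corner is extremal for both. Reflecting the axes preserves (MS), so assume this corner minimizes both. Its two sides then have positive slope.

Call the directions $-\partial_a,-\partial_b$ *descending* and the other two *ascending*. Reflection at a side of positive slope preserves this type. If the third side has negative slope, only ascending chords end on it, and they are reflected into descending ones.

Every infinite orbit is therefore eventually monotone in both $a$ and $b$, and so converges to a point. Arbitrarily short chords of both kinds occur only near trapping corners. This proves (M3).

If the third side has negative slope, all separatrices are descending, while every chord ending at a corner is ascending. If it has positive slope, two corners are trapping and carry no chords. A separatrix from the remaining corner is monotone, so it cannot return. In both cases (M2) holds.

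By Theorem 1, the singular spectrum of $P$ lies in a finite set. Hence there is no singular continuous spectrum. ∎
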